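\documentclass[a4paper,11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{times,amsmath,amssymb,amsthm,thmtools,thm-restate,xspace,tcolorbox}
\usepackage[hidelinks]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Oh}{\mathcal{O}}
\DeclareMathOperator{\rank}{rank}
\newcommand{\NR}{\textsc{Nonnegative Rank}\xspace}
\newcommand{\SF}{\textsc{Simplicial Factorization}\xspace}
\newcommand{\IFa}{\textsc{Interval Factorization}\xspace}
\newcommand{\Part}{\textsc{Partition}\xspace}
\newcommand{\defprob}[3]{\begin{tcolorbox}[colback=gray!5!white,colframe=gray!75!black]
#1\\ \textbf{Input:} #2\\ \textbf{Question:} #3\end{tcolorbox}}
\newtheorem{thm}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}[lemma]{Proposition}

\title{Tight Time Bounds for Nonnegative Rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the time needed to decide whether a nonnegative $n\times n$ matrix has nonnegative rank at most~$r$. Moitra's algorithm takes $2^{\Oh(r^3)}n^{\Oh(r^2)}$ time, while Arora, Ge, Kannan, and Moitra excluded $n^{o(r)}$ time under the Exponential Time Hypothesis (ETH).

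We close this gap by showing that, under ETH, both factors in Moitra's bound are necessary. First, no algorithm runs in $f(r)\,n^{o(r^2)}$ time, even on matrices of rank $r$ with polynomially bounded integer entries. Second, no algorithm runs in $2^{o(r^3)}n^{\Oh(r^2)}$ time.

More generally, we give algorithms and matching reductions for all sufficiently large $r\le n/2$. The complexity is $2^{\Theta(\min\{nr,\;r^3+r^2\log n\})}$ for arbitrary matrices and $(n/r)^{\Theta(r^2)}$ for matrices of rank~$r$. As a function of $n$ alone, it is $2^{\Theta(n^2)}$.
\end{abstract}

\section{Introduction}

The \emph{nonnegative rank} $\rank_+(M)$ of a nonnegative matrix $M$ is the least number of nonnegative rank-one matrices that sum to $M$. It measures the size of extended formulations of polytopes~\cite{Yannakakis,Fiorini}, and computing it is the exact form of nonnegative matrix factorization, a basic tool in machine learning~\cite{LeeSeung,Gillis}. Zero rows and columns do not affect it, so we take $M$ to be square. Throughout, $L$ denotes the bit length of the input.

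\defprob{\NR}{A nonnegative rational $n\times n$ matrix $M$ and an integer $r\le n$.}{Are there $A\in\R_{\ge0}^{n\times r}$ and $B\in\R_{\ge0}^{r\times n}$ with $M=AB$?}

Since $\rank_+(M)\ge\rank(M)$, the smallest interesting value of $r$ is the rank of $M$. This case has been studied separately, also under the name \textsc{Exact NMF}. It is equivalent to fitting a simplex between a finite point set and a surrounding polyhedron in $\R^{r-1}$~\cite{Vavasis}.

\defprob{\SF}{A nonnegative rational $n\times n$ matrix $M$ of rank $r$.}{Is $\rank_+(M)=r$?}

Arora, Ge, Kannan, and Moitra~\cite{AGKM} proved that both problems are in P for every fixed $r$. They solved \SF in $n^{\Oh(r^2)}L^{\Oh(1)}$ time, and they showed that $n^{o(r)}$ time would contradict the Exponential Time Hypothesis (ETH). Moitra~\cite{Moitra} then obtained the exponent $\Oh(r^2)$ for \NR. His bound is often quoted as $n^{\Oh(r^2)}$. With the dependence on $r$ written out, it is
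\[
2^{\Oh(r^3)}\,n^{\Oh(r^2)}\,L^{\Oh(1)}.
\]
These results leave open where between $r$ and $r^2$ the right exponent of $n$ lies, and whether the factor $2^{\Oh(r^3)}$ is needed. We are not aware of a later improvement on either side.

\subparagraph{Our contribution.}
Our first theorem shows that the exponent of $n$ is quadratic, already in the simplicial case.

\begin{restatable}{thm}{quadratic}\label{thm:quadratic}
Assuming ETH, there is $\delta>0$ such that, for every sufficiently large fixed $r$, \SF cannot be solved in $\Oh(n^{\delta r^2})$ time. This holds even for integer matrices with entries at most $n^{C}$, where $C$ is an absolute constant.
\end{restatable}

In particular, neither problem has an $f(r)L^{o(r^2)}$-time algorithm, for any function $f$. Our second theorem shows that the other factor in Moitra's bound is also necessary.

\begin{restatable}{thm}{cubic}\label{thm:cubic}
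Assuming ETH, \NR cannot be solved in $2^{o(r^3)}L^{\Oh(r^2)}$ time.
\end{restatable}

Thus the two problems differ under ETH: the bound $n^{\Oh(r^2)}L^{\Oh(1)}$ holds for \SF and fails for \NR. Our last theorem treats $n$ and $r$ jointly. Its lower bounds are stated as reductions from \Part, which under ETH needs time exponential in the number of input numbers.

\begin{restatable}{thm}{tradeoff}\label{thm:tradeoff}
Put $\Phi(n,r)=\min\{nr,\ r^3+r^2\log n\}$ for \NR and $\Phi(n,r)=r^2\log(n/r)$ for \SF. There is $c>0$ such that the following holds for both problems and all $400\le r\le n/2$.
\begin{enumerate}
\item[(a)] The problem can be solved in $2^{\Oh(\Phi(n,r))}L^{\Oh(1)}$ time.
\item[(b)] Given $n$, $r$, and a \Part instance with at most $c\,\Phi(n,r)$ numbers, an equivalent instance with these values of $n$ and $r$ can be built in time polynomial in $n$ and the length of the \Part instance.
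\end{enumerate}
\end{restatable}

Taking $r=\lfloor n/2\rfloor$ in (b) excludes $2^{o(n^2)}L^{\Oh(1)}$ time under ETH. So, in terms of $n$, one cannot beat the method that treats every entry of $A$ and $B$ as an unknown. Part~(a) is known for \NR, and for \SF it is a small refinement of~\cite{AGKM}. The main new content is in the lower bounds.

Our approach parallels the proof by Bentert, Fomin, Golovach, Saha, Seetharaman, Simonov, and Upasana~\cite{Bentert} that enumerating sign conditions is optimal for clustering points by lines. They use a counting argument to force each line of a solution to follow one row or one column of a grid. The freedom that is left encodes discrete choices. Each choice is made twice, horizontally and vertically, and the copies are compared where they cross.

We treat the rank-one terms of a factorization in a similar way. A counting argument forces each term to follow one row or one column of a $3\times3$ grid. Each choice is made once in a row and once in a column of a matrix, and an inner product compares the copies. The main difference is the amount of freedom left. A line in~\cite{Bentert} stores one choice, whereas each of our grids stores $\Theta(r)$ real numbers on average. Each of these numbers carries $\Theta(\log n)$ bits in Theorem~\ref{thm:quadratic} and $\Theta(r)$ bits in Theorem~\ref{thm:cubic}.

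\subparagraph{Related Work.}
Cohen and Rothblum~\cite{CohenRothblum} observed that the nonnegative rank can be computed by quantifier elimination. Vavasis~\cite{Vavasis} proved that \SF is NP-hard. The lower bound of~\cite{AGKM} builds on his geometric formulation and on the hardness of $d$-\textsc{Sum}~\cite{PW}. It spends a constant number of dimensions on each summand, which is why its exponent is linear in $r$.

Optimal factorizations of rational matrices may need irrational entries~\cite{Chistikov,ShitovReview}, and Shitov~\cite{ShitovUniv} showed that \NR is complete for the existential theory of the reals. His gadgets~\cite{ShitovReview,ShitovUniv} introduce a variable that ranges over an interval, at a constant cost in rank per variable. Lemma~\ref{lem:interval} serves a similar purpose, but its cost depends only on the inner dimension and not on the number of variables. The folding in Lemma~\ref{lem:fold} follows the polygon construction of Ben-Tal and Nemirovski~\cite{BTN} and the sawtooth approximation of the square used by Yarotsky~\cite{Yarotsky}.

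\section{Preliminaries}

We write $[h]=\{1,\dots,h\}$, and logarithms are binary. The symbols $e_i$, $\mathbf 1$, and $I$ denote a unit vector, an all-ones vector, and an identity matrix. The \emph{terms} of a factorization $AB$ are the products of the $t$th column of $A$ with the $t$th row of $B$. By \emph{normalizing} a factorization we mean permuting its terms and multiplying columns of $A$ by positive numbers while dividing the corresponding rows of $B$ by the same numbers. In a nonnegative factorization of a block diagonal matrix, every term is supported in one block. Hence $\rank_+$ is additive over diagonal blocks.

\medskip\noindent\textbf{Complexity.}
ETH asserts that, for some $\varepsilon>0$, no algorithm decides 3-SAT on $v$ variables in $\Oh(2^{\varepsilon v})$ time~\cite{IPZ}; see~\cite{Cygan} for background. In \Part we are given nonnegative rationals $s_1,\dots,s_\nu$ and ask for signs $\varepsilon_i\in\{-1,1\}$ with $\sum_i\varepsilon_is_i=0$. We may append zeros, and we always rescale so that $\sum_i s_i\le 1/2$.

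\begin{proposition}\label{prop:eth}
Assuming ETH, there is $\delta_0>0$ such that 3-SAT with $\mu$ clauses cannot be solved in $\Oh(2^{\delta_0\mu})$ time, and \Part with $\nu$ numbers of $\Oh(\nu)$ bits cannot be solved in $\Oh(2^{\delta_0\nu})$ time.
\end{proposition}

The first claim follows from the sparsification lemma~\cite{IPZ}. The second follows from the first, because the textbook reduction through \textsc{Subset Sum}~\cite[Chapter~34]{CLRS} produces $\Oh(\mu)$ integers of $\Oh(\mu)$ bits.

\section{Forcing a factorization with grids}

All our reductions pass through the following problem. Its matrices may have entries of either sign.

\defprob{\IFa}{A rational $n_1\times n_2$ matrix $N$, an integer $k\ge1$, and a nonempty bounded closed interval with rational endpoints for each entry of two unknown matrices $X\in\R^{n_1\times k}$ and $Y\in\R^{k\times n_2}$.}{Can the entries be chosen in their intervals so that $XY=N$?}

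We reduce it to \NR with $r=6k$. Consider a $3\times3$ grid with its nine points and its six \emph{lines}, the three rows followed by the three columns. Let $\Gamma$ be the $9\times 6$ point--line incidence matrix. Its kernel is spanned by
\[
\lambda=(1,1,1,-1,-1,-1)^T,
\]
so $\Gamma$ has rank $5$. Let $\Gamma_k$ be the block diagonal incidence matrix of $k$ disjoint grids. The entry $(p,p')$ of $\Gamma_k\Gamma_k^T$ is the number of lines that contain both $p$ and $p'$.

\begin{lemma}\label{lem:grid}
The matrix $\Gamma_k\Gamma_k^T$ has nonnegative rank $6k$. Every nonnegative factorization $AB$ of it with $6k$ terms can be normalized to $A=\Gamma_k$ and $B=\Gamma_k^T$.
\end{lemma}

\begin{proof}
A \emph{link} is an ordered pair of distinct points on a common line. There are $36k$ links, and the matrix has entry $1$ at each of them. Let $R\times S$ be the support of a nonzero term of a nonnegative factorization. Every point of $R$ shares a line with every point of $S$, so all these points lie in one grid. We claim that $R\times S$ contains at most six links, with equality only if $R=S$ is a line.

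If $R$ or $S$ is a single point, there are at most four links. So let $|R|,|S|\ge2$, and take two distinct points of $R$. If they share no line, then $S$ consists of the other two corners of the rectangle that they span. These corners share no line either, so $|R|=2$ and there are at most four links. If the two points lie on a line $\ell$, then $S\subseteq\ell$. Since $|S|\ge2$, also $R\subseteq\ell$. The claim follows.

Every link is covered by a term, so at least $6k$ terms are needed. If there are exactly $6k$, then each covers six links and no link is covered twice. The terms therefore correspond bijectively to the lines. The term $ab^T$ of a line $\ell$ has support $\ell\times\ell$ and satisfies $a_pb_{p'}=1$ for all distinct $p,p'\in\ell$. As $\ell$ has three points, $a$ is constant on $\ell$ and $b$ is the reciprocal constant.
\end{proof}

Now append rows and columns to $\Gamma_k\Gamma_k^T$. In each grid, a new row of $A$ or column of $B$ is determined only up to a multiple of $\lambda$. These multiples will be the entries of $X$ and $Y$.

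\begin{lemma}\label{lem:interval}
Suppose we are given an instance of \IFa and integers $n,r$ with
\[
6k\le r\le n/2\qquad\text{and}\qquad \max\{n_1,n_2\}+9k\le n/2 .
\]
In time polynomial in $n$ and the length of the instance, we can build a nonnegative $n\times n$ matrix $M$ such that $\rank_+(M)\le r$ if and only if the instance is a yes-instance. If $\rank(N)=k$, then $\rank(M)=r$. If all input numbers are integers of absolute value at most $\Delta$, where $\Delta\ge1$, then $M$ has integer entries of size $\Oh(k\Delta^2)$.
\end{lemma}

\begin{proof}
Write $t^+=\max\{t,0\}$ and $t^-=\max\{-t,0\}$. To an interval $[l,u]$ assign the vector
\[
\alpha=\bigl(-l,\ -l,\ -l+3(l+u)^+,\ u,\ u,\ u+3(l+u)^-\bigr)^T .
\]
Then $\lambda^T\alpha=0$, and
\begin{equation}\label{eq:alpha}
\alpha+x\lambda\ge0\quad\Longleftrightarrow\quad l\le x\le u .
\end{equation}
Obtain $A_0\in\R^{n_1\times 6k}$ by replacing each entry of $X$ by the row vector $\alpha^T$ of its interval. Obtain $B_0\in\R^{6k\times n_2}$ by replacing each entry of $Y$ by the column vector $\alpha$ of its interval. Let $\Lambda\in\R^{k\times6k}$ be block diagonal with $k$ blocks $\lambda^T$. We have $\Gamma_k\Lambda^T=0$, $A_0\Lambda^T=0$, $\Lambda B_0=0$, and $\Lambda\Lambda^T=6I$. Hence, for all $X$ and $Y$,
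\begin{equation}\label{eq:product}
\begin{pmatrix}\Gamma_k\\ A_0+X\Lambda\end{pmatrix}
\begin{pmatrix}\Gamma_k^T& B_0+\Lambda^TY\end{pmatrix}
=\begin{pmatrix}\Gamma_k\Gamma_k^T&\Gamma_kB_0\\ A_0\Gamma_k^T&A_0B_0+6XY\end{pmatrix}.
\end{equation}
Let $M_0$ be the right-hand side with $N$ in place of $XY$.

If $X,Y$ is a solution, then by~\eqref{eq:alpha} the left-hand side is a nonnegative factorization of $M_0$ with $6k$ terms. Conversely, take any such factorization. By Lemma~\ref{lem:grid}, applied to the upper left block, we can normalize it so that the first $9k$ rows of the left factor form $\Gamma_k$ and the first $9k$ columns of the right factor form $\Gamma_k^T$. Let $A'$ and $B'$ consist of the remaining rows and columns. The off-diagonal blocks give $(A'-A_0)\Gamma_k^T=0$ and $\Gamma_k(B'-B_0)=0$. The columns of $\Lambda^T$ span $\ker\Gamma_k$, so $A'=A_0+X\Lambda$ and $B'=B_0+\Lambda^TY$ for some $X,Y$. Their entries lie in the prescribed intervals by~\eqref{eq:alpha}, and $XY=N$ by~\eqref{eq:product}.

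The rows of $A_0$ and the columns of $B_0$ are orthogonal to $\ker\Gamma_k$. Thus $A_0=T\Gamma_k$ and $B_0=\Gamma_k^TT'$ for some matrices $T,T'$. Block elimination turns $M_0$ into the block diagonal matrix with blocks $\Gamma_k\Gamma_k^T$ and $6N$. Therefore $\rank(M_0)=5k+\rank(N)$.

If $M_0\ge0$, let $M$ have the diagonal blocks $M_0$ and $I_{r-6k}$, padded with zeros to size $n\times n$. If $M_0$ has a negative entry, the input is a no-instance, and we use the blocks $\Gamma\Gamma^T$ and $I_{r-5}$ instead. That matrix has rank $r$ and nonnegative rank $r+1$. The bound on the entries is immediate from the construction.
\end{proof}

\section{An $n^{\Omega(r^2)}$ lower bound for simplicial factorization}\label{sec:quadratic}

When $\rank(N)=k$, \IFa lets us place linear constraints on the columns of an invertible matrix $G\in\R^{k\times k}$ and on the rows of $G^{-1}$. A \emph{column condition} consists of a vector $d\in\mathbb{Q}^k$, its \emph{direction}, and an interval for each of the $k$ entries of $d^TG$. A \emph{row condition} consists of a direction $d$ and an interval for each entry of $G^{-1}d$. One condition thus constrains all columns, or all rows, with common coefficients but separate bounds.

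\begin{lemma}\label{lem:inverse}
Consider $n_1$ column conditions and $n_2$ row conditions, where the first $k$ directions of each kind are $e_1,\dots,e_k$. Whether some invertible $G$ satisfies them is an instance of \IFa with an $n_1\times n_2$ matrix $N$ of rank $k$.
\end{lemma}

\begin{proof}
Let the rows of $D_1$ be the directions of the column conditions, and let the columns of $D_2$ be those of the row conditions. Put $N=D_1D_2$ and use the given intervals for $X$ and $Y$. The upper left $k\times k$ block of $N$ is $I$, so $\rank(N)=k$. For invertible $G$, the matrices $X=D_1G$ and $Y=G^{-1}D_2$ satisfy $XY=N$.

Conversely, let $XY=N$. Let $G$ consist of the first $k$ rows of $X$, and $H$ of the first $k$ columns of $Y$. Then $GH=I$, $XH=D_1$, and $GY=D_2$. So $X=D_1G$ and $Y=G^{-1}D_2$.
\end{proof}

We next store an $h\times h$ table of integers from $[K]$, where $K\ge2$, in a matrix of order $k=6h+1$. Using the column conditions with unit directions, we fix entries of $G$ so that
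\[
G=\begin{pmatrix}I&U&0\\0&I&V\\0&0&I\end{pmatrix},
\qquad\text{and hence}\qquad
G^{-1}=\begin{pmatrix}I&-U&UV\\0&I&-V\\0&0&I\end{pmatrix}.
\]
Here $U$ and $V^T$ have size $h\times(4h+1)$. The $i$th row of $U$ and the $i$th column of $V$ are required to have the form
\[
(x_i,\ p_i,\ \mathbf 1,\ z_i,\ t_i)\qquad\text{and}\qquad(-2y_i,\ \mathbf 1,\ q_i,\ 0,\ 0)^T,
\]
where $x_i,p_i,z_i,y_i,q_i\in\R^h$ and $t_i\in\R$ are unknown. We write $x_{ij}$ for the $j$th entry of $x_i$, and likewise for the other vectors. For all $i,j\in[h]$ and $a\in[K]$ we impose
\begin{gather}
1\le x_{ij}\le K,\qquad 1\le y_{ij}\le K,\label{eq:A1}\\
p_{ij}-(2a+1)x_{ij}\ge-a(a+1),\qquad q_{ij}-(2a+1)y_{ij}\ge-a(a+1),\label{eq:A2}\\
(UV)_{ii}=0.\label{eq:A3}
\end{gather}

\begin{lemma}\label{lem:table}
Constraints \eqref{eq:A1}--\eqref{eq:A3} hold if and only if $x_{ij}=y_{ij}\in[K]$ and $p_{ij}=q_{ij}=x_{ij}^2$ for all $i,j$.
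\end{lemma}

\begin{proof}
The first inequality of~\eqref{eq:A2} says that $p_{ij}-x_{ij}^2\ge(x_{ij}-a)(a+1-x_{ij})$, and the second says the same about $q_{ij}$ and $y_{ij}$. Moreover,
\[
(UV)_{ii}=\sum_{j=1}^h\Bigl((p_{ij}-x_{ij}^2)+(q_{ij}-y_{ij}^2)+(x_{ij}-y_{ij})^2\Bigr).
\]
The stated values are feasible because $(x-a)(a+1-x)\le0$ for every integer $x$. Conversely, taking $a=\lfloor x_{ij}\rfloor$ gives $p_{ij}\ge x_{ij}^2$, strictly unless $x_{ij}$ is an integer. Similarly $q_{ij}\ge y_{ij}^2$. By~\eqref{eq:A3}, all three parts of every summand vanish.
\end{proof}

Constraints~\eqref{eq:A1} and~\eqref{eq:A3} use the unit directions. The inequalities~\eqref{eq:A2} constrain the $i$th row of $U$, which appears negated in a row of $G^{-1}$, and the $i$th column of $V$, which appears in a column of $G$. Their directions depend on $j$ and $a$ but not on $i$. So the table needs $k+hK$ conditions of each kind. We double the inequalities for $q_{ij}$ to make their directions integral. We may add linear constraints within a row of $U$ as further row conditions, and within a column of $U$ as further column conditions.

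Every interval endpoint that we leave unspecified is set to $\pm\Delta$, where $\Delta=3k^2K^5$. This excludes none of the solutions constructed below. Those have $|z_{ij}|,|t_i|\le1$, so the entries of $G$ and $G^{-1}$ are at most $kK^4$ in absolute value, and all our directions have entries of absolute value at most $3K$.

\quadratic*

\begin{proof}
Fix $r$, and put $g=\lfloor r/84\rfloor$ and $h=2g$. Then $6k\le42h\le r$. Take a 3-CNF formula with $\mu$ clauses. We spread an assignment over the table so that each cell holds $\Oh(\mu/g^2)$ bits and each check involves a single row or column.

Split the clauses into $g$ groups of size at most $\lceil\mu/g\rceil$. The \emph{type} of a variable is the set of clause groups in which it occurs. Split the variables into $g$ groups, dividing each of the at most $2^g$ types as evenly as possible. Let $W_{ij}$ be the set of variables of group $j$ that occur in clause group $i$. Then
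\[
|W_{ij}|\le w:=\bigl\lceil 3\lceil\mu/g\rceil/g\bigr\rceil+2^g .
\]
Put $K=2^w$. For all $i,j\in[g]$, fix a map from $[K]$ onto the truth assignments of $W_{ij}$. We store such an assignment in the two cells $(i,i+j)$ and $(g+j,i+j)$. Different pairs $(i,j)$ use different cells. The two cells lie in the same column, so one column condition enforces $x_{i,i+j}=x_{g+j,i+j}$.

One row condition can forbid the combination of values $a_1,\dots,a_m$ in distinct cells $(i,j_1),\dots,(i,j_m)$ of any row $i$. Indeed, by Lemma~\ref{lem:table}, the left-hand side of
\[
\sum_{l=1}^m\bigl(p_{ij_l}-2a_lx_{ij_l}+a_l^2\bigr)\ge1
\]
equals $\sum_l(x_{ij_l}-a_l)^2$. In row $g+j$, we forbid all pairs of values that disagree on a variable. In row $i\le g$, the variables of a clause of group $i$ are stored in at most three cells, and we forbid all combinations of values that falsify the clause.

A satisfying assignment gives a solution, with $x_{ij}=1$ in the unused cells and all $z_{ij}$ and $t_i$ equal to zero. Conversely, in any solution, row $g+j$ defines a consistent assignment to variable group $j$. Row $i$ contains restrictions of these assignments, so together they satisfy clause group $i$.

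As $r$ is fixed, there are $\Oh(K^3)$ distinct conditions. Lemmas~\ref{lem:inverse} and~\ref{lem:interval} yield an equivalent instance of \SF of rank $r$ with
\[
K\le n=\Oh(K^3)=\Oh\bigl(2^{9\mu/g^2}\bigr).
\]
Its entries are integers of size $\Oh(k\Delta^2)\le n^C$. The construction takes time polynomial in $n+\mu$, with a degree independent of $r$. Since $g\ge r/168$, an $\Oh(n^{\delta r^2})$-time algorithm would decide the formula in $\Oh(2^{\gamma\mu})$ time, where $\gamma=9\cdot168^2\,\delta+\Oh(1/r^2)$. For small $\delta$ and large $r$, this contradicts Proposition~\ref{prop:eth}.
\end{proof}

The proof above needs $n$ to be much larger than $r$. Starting from \Part removes this restriction, at the price of larger entries.

\begin{lemma}\label{lem:partsimp}
Let $400\le r\le n/2$, $h=\lfloor r/80\rfloor$, and $w=\lfloor\log(n/r)\rfloor$. Then \Part with $h^2w$ numbers reduces to \SF with parameters $n$ and $r$, in time polynomial in $n$ and the input length.
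\end{lemma}

\begin{proof}
Put $K=2^w$ and give $w$ of the numbers to each cell $(i,j)$ of the table. List their signed sums as $\sigma_{ij}(1),\dots,\sigma_{ij}(K)\in[-\frac12,\frac12]$. In addition to \eqref{eq:A1}--\eqref{eq:A3}, require
\[
|z_{ij}-\sigma_{ij}(a)|\le p_{ij}-2ax_{ij}+a^2\quad(a\in[K]),\qquad
t_i=\sum_jz_{ij},\qquad\sum_it_i=0 .
\]
By Lemma~\ref{lem:table}, the right-hand side of the inequality is $(x_{ij}-a)^2$. For $a=x_{ij}$ it forces $z_{ij}=\sigma_{ij}(x_{ij})$. For every other $a$ it then holds, since its left-hand side is at most $1$. Hence the system is feasible exactly when one signed sum can be chosen in each cell so that the total is zero.

Each absolute value gives two linear inequalities whose directions depend only on $j$ and $a$. We have therefore added $2hK+1$ row conditions and one column condition. Now $6k\le42h\le r$ and
\[
\max\{n_1,n_2\}+9k\le10k+3hK+1\le40hK\le n/2 ,
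\]
so Lemmas~\ref{lem:inverse} and~\ref{lem:interval} apply.
\end{proof}

\section{A $2^{\Omega(r^3)}$ lower bound for nonnegative rank}

We now use \IFa with $N=0$. The matrix $X$ is then the coefficient matrix of a homogeneous linear system, and each column of $Y$ is a solution of this system within its own bounds. In contrast to Section~\ref{sec:quadratic}, $X$ no longer determines $Y$, so each column has $\Theta(k)$ variables of its own. A column will read one number from $X$, square it, and use these variables to extract $\Theta(k)$ bits from it.

We begin with the extraction. Let $s_1,\dots,s_h\in[0,1]$ and $c_l=2^{h-l}$. Consider the following constraints on $y,u_0,\dots,u_h,v_1,\dots,v_h$, where $l$ ranges over $[h]$:
\begin{gather}
u_h=0,\qquad y-2\sum_{l}c_lu_l=\sum_lc_l^2,\label{eq:B1}\\
u_l-u_{l-1}\ge-c_l,\qquad u_l+u_{l-1}\ge-c_l,\label{eq:B2}\\
u_l-u_{l-1}+v_l\ge s_l-c_l,\qquad u_l+u_{l-1}-v_l\ge s_l-c_l,\qquad -s_l\le v_l\le s_l.\label{eq:B3}
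\end{gather}
The numbers $s_l$ occur only in the bounds. This is what allows columns with different numbers to share one coefficient matrix.

\begin{lemma}\label{lem:fold}
A vector $v$ extends to a solution of \eqref{eq:B1}--\eqref{eq:B3} with $y=u_0^2$ if and only if $v_l\in\{-s_l,s_l\}$ for all $l$. In this case the extension can be chosen with $|u_0|,\dots,|u_h|<2^h$.
\end{lemma}

\begin{proof}
Put $d_l=u_l+c_l-u_{l-1}$ and $d_l'=u_l+c_l+u_{l-1}$. If $u_h=0$, then
\[
\sum_ld_ld_l'=\sum_l\bigl((u_l+c_l)^2-u_{l-1}^2\bigr)=\sum_l(2c_lu_l+c_l^2)-u_0^2 .
\]
So, for $u_h=0$ and $y=u_0^2$, the constraints are equivalent to
\[
\sum_ld_ld_l'=0,\qquad d_l,d_l'\ge0,\qquad d_l+v_l\ge s_l,\qquad d_l'-v_l\ge s_l,\qquad|v_l|\le s_l .
\]
In a solution, for each $l$ either $d_l=0$, which gives $v_l=s_l$, or $d_l'=0$, which gives $v_l=-s_l$.

Conversely, let $v_l=\varepsilon_ls_l$ with $\varepsilon_l\in\{-1,1\}$. Define $u_h=0$ and $u_{l-1}=\varepsilon_l(u_l+c_l)$. Downward induction gives $|u_l|\le2^{h-l}-1$, so $u_l+c_l\ge1$. If $\varepsilon_l=1$, then $d_l=0$ and $d_l'\ge2$. If $\varepsilon_l=-1$, then $d_l'=0$ and $d_l\ge2$. Since $s_l\le1$, all constraints hold.
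\end{proof}

\begin{lemma}\label{lem:partgen}
Let $400\le r\le n/2$, $h=\lfloor r/400\rfloor$, and $m=\min\{h^2,\lfloor n/12\rfloor\}$. Then \Part with $mh$ numbers reduces to \NR with parameters $n$ and $r$, in time polynomial in $n$ and the input length.
\end{lemma}

\begin{proof}
Choose $m$ cells of $[h]^2$, call them \emph{active}, and give $h$ of the numbers to each. An active cell $(i,j)$ has three unknown \emph{coefficients} $x_{ij},x'_{ij},z_{ij}\in[-2^h,2^h]$. For the other cells, these coefficients are fixed to zero.

We use $5h+2$ \emph{variables}: the entries of $a,b,t,v\in\R^h$, together with $u_0,\dots,u_h$ and $y$. We consider $7h+4$ linear forms in these variables. The first $3h$ are
\[
F_i=\sum_jx_{ij}a_j-u_0,\qquad F_i'=\sum_jx'_{ij}b_j-y,\qquad F_i''=\sum_jz_{ij}a_j-t_i\qquad(i\in[h]).
\]
The next three are
\[
E_1=u_0-y,\qquad E_2=\sum_jb_j-u_0,\qquad E_3=\sum_it_i-\sum_lv_l .
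\]
The last $4h+1$ are the forms with more than one variable that occur in \eqref{eq:B1}--\eqref{eq:B3}.

Let $Z$ be the coefficient matrix of these forms. Each unknown coefficient occurs in exactly one entry of $Z$, so the shape $X=(Z\ \ {-I})$ can be prescribed by intervals. The inner dimension is $k=12h+6$. The equation $XY=0$ says that each column of $Y$ lists values of the variables, followed by the resulting values of the forms. The intervals of a column thus define a \emph{test}: a set of bounds on variables and forms that some values of the variables must meet. Unspecified endpoints are $\pm k8^h$. We use $2m+1$ tests.

\begin{itemize}
\item The \emph{copy test} of an active cell $(i,j)$ requires $a=b=e_j$ and $F_i=F'_i=E_1=0$.
\item The \emph{sign test} of an active cell $(i,j)$ requires $a=e_j$, $b_{j'}=0$ for $j'\ne j$, $t_{i'}=0$ for $i'\ne i$, and $F_i=F'_i=F''_i=E_2=E_3=0$. It also requires \eqref{eq:B1}--\eqref{eq:B3} for the $h$ numbers of this cell.
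\item The \emph{sum test} requires $a=\mathbf 1$, $v=0$, $F''_i=0$ for all $i$, and $E_3=0$.
\end{itemize}

Suppose that, for some coefficients, all tests can be met. The copy tests give $x'_{ij}=x_{ij}$. In the sign test of $(i,j)$ we then have
\[
b_j=u_0=x_{ij},\qquad y=x'_{ij}b_j=u_0^2,\qquad z_{ij}=t_i=\sum_lv_l .
\]
By Lemma~\ref{lem:fold}, $z_{ij}$ is a signed sum of the numbers of the cell. The sum test gives $\sum_{i,j}z_{ij}=0$, so the \Part instance has a solution.

Conversely, take a solution of \Part. For each active cell, let $v$ list its signed numbers, extend $v$ by Lemma~\ref{lem:fold}, and put $x_{ij}=x'_{ij}=u_0$ and $z_{ij}=\sum_lv_l$. The sign test is met by this extension together with $b_j=u_0$ and $t_i=z_{ij}$. The copy test is met by $u_0=y=x_{ij}$, and the sum test by $t_i=\sum_jz_{ij}$. In each test, the remaining unconstrained variables are set to zero. All entries of $Z$ are at most $2^h$ and all variables at most $4^h$ in absolute value, so the default bounds hold as well.

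Finally, $k\le18h$, $n_1=7h+4\le11h$, and $n_2=2m+1\le3m$. Hence $6k\le r$, and each of $n_1$, $n_2$, and $9k$ is at most $n/4$. Lemma~\ref{lem:interval} completes the reduction.
\end{proof}

\cubic*

\begin{proof}
Take a \Part instance with $\nu$ numbers of $\Oh(\nu)$ bits. Put $h=\lceil\nu^{1/3}\rceil$, $r=400h$, and $n=r^2$. In Lemma~\ref{lem:partgen} we then have $mh=h^3\ge\nu$. So we obtain, in polynomial time, an equivalent instance of length $L=\nu^{\Oh(1)}$. Solving it in time
\[
2^{o(r^3)}L^{\Oh(r^2)}=2^{o(\nu)+\Oh(\nu^{2/3}\log\nu)}=2^{o(\nu)}
\]
would contradict Proposition~\ref{prop:eth}.
\end{proof}

\section{Matching algorithms}

Like the algorithms in~\cite{AGKM,Moitra,Bentert}, the upper bounds rely on real algebraic geometry. A \emph{cell} of a finite family of real polynomials is a connected component of a set obtained by prescribing the sign of each polynomial.

\begin{proposition}[{\cite[Theorem 13.22 and Chapter 10]{BPR}}]\label{prop:bpr}
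Given $s$ polynomials of degree at most $d\ge2$ in $\kappa$ variables with integer coefficients of at most $\tau$ bits, one can compute in $s^{\kappa+1}d^{\Oh(\kappa)}\tau^{\Oh(1)}$ time a set of real algebraic points that meets every cell, together with the signs of the polynomials at these points. The sign of a further such polynomial at one of the points can be found in $d^{\Oh(\kappa)}\tau^{\Oh(1)}$ time.
\end{proposition}

Since the exact dependence on $r$ matters here, we include short derivations of the known bounds too.

\tradeoff*

\begin{proof}
We start with~(b). Lemma~\ref{lem:partsimp} encodes $\Omega(r^2\log(n/r))$ numbers, which proves the claim for \SF. Lemma~\ref{lem:partgen} encodes $\Omega(\min\{nr,r^3\})$ numbers. For \NR we use whichever lemma encodes more. If $n\le r^2$, then $\Phi(n,r)=nr=\min\{nr,r^3\}$. If $n>r^2$, then $\min\{nr,r^3\}=r^3$ and $\Phi(n,r)\le r^3+2r^2\log(n/r)$. In both cases $\Omega(\Phi(n,r))$ numbers are encoded.

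For~(a), we may assume that $\rho=\rank(M)$ satisfies $1\le\rho\le r$. Compute a rational factorization $M=UV$ with $U$ of size $n\times\rho$ and $V$ of size $\rho\times n$. We give three algorithms.

\medskip\noindent\emph{Time $2^{\Oh(nr)}L^{\Oh(1)}$ for \NR.}
As in~\cite{CohenRothblum}, we introduce an unknown for every entry of the factors. We have $\rank_+(M)\le r$ if and only if
\[
\sum_{i,j}\Bigl(M_{ij}-\sum_{t=1}^ra_{it}^2b_{tj}^2\Bigr)^2
\]
has a real zero. This is a single polynomial of degree $8$ in $2nr$ variables, so Proposition~\ref{prop:bpr} gives the bound.

\medskip\noindent\emph{Time $2^{\Oh(r^3)}n^{\Oh(r^2)}L^{\Oh(1)}$ for \NR.}
This is Moitra's bound~\cite{Moitra}. We derive it from Yannakakis's correspondence between factorizations and extended formulations~\cite{Yannakakis}; compare~\cite{ShitovPsd}. We claim that $\rank_+(M)\le r$ if and only if there are $P\in\R^{\rho\times r}$ and $E\in\R^{r\times r}$ such that
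\begin{itemize}
\item for each column $v_j$ of $V$, some $z_j\ge0$ satisfies $Pz_j=v_j$ and $Ez_j=0$, and
\item for each row $u_i$ of $U$, some row vector $\eta_i$ satisfies $u_iP+\eta_iE\ge0$.
\end{itemize}
If these exist, then $(u_iP+\eta_iE)z_j=u_iv_j=M_{ij}$ gives a nonnegative factorization. Conversely, let $M=AB$ be one with $r$ terms. Put $P=U'A$, where $U'$ is a left inverse of $U$, and choose $E$ whose kernel is the column space of $B$. Then $PB=V$, so the columns of $B$ serve as the $z_j$. Also $(A-UP)B=0$, so each row of $A-UP$ lies in the row space of $E$. This proves the claim.

Each of the $2n$ requirements is a linear feasibility problem, which in standard form has $\Oh(r)$ equations and $\Oh(r)$ nonnegative variables. Its coefficients have degree at most one in the entries of $P$ and $E$. It is feasible exactly when it has a basic feasible solution. By Cramer's rule, this can be read off from the signs of the $2^{\Oh(r)}$ minors of its augmented matrix. It remains to apply Proposition~\ref{prop:bpr} to all these minors, which are $n2^{\Oh(r)}$ polynomials of degree $\Oh(r)$ in at most $2r^2$ variables.

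\medskip\noindent\emph{Time $(n/r)^{\Oh(r^2)}L^{\Oh(1)}$ for \SF.}
Here $\rho=r$, and every factorization with $r$ terms is $(UG)(HV)$ for $r\times r$ matrices with $GH=I$. Let $Q$ be the sum of squares of the entries of $GH-I$. Let $\mathcal F$ be the family of the $2nr$ entries of $UG$ and $HV$, which are linear forms in $2r^2$ variables. We must decide whether the set $S$ defined by $Q=0$ and $f\ge0$ for all $f\in\mathcal F$ is nonempty.

Suppose it is, and pick a point of $S$ at which the subfamily $\mathcal F_0$ of vanishing forms is inclusion-maximal. Let $T$ be the connected component of this point in the common zero set of $Q$ and $\mathcal F_0$. The set $S\cap T$ is closed in $T$. It is also open in $T$, because by maximality all forms outside $\mathcal F_0$ are positive on it. Hence $T\subseteq S$. Replacing $\mathcal F_0$ by a maximal linearly independent subfamily does not change the zero set.

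It therefore suffices to try every subfamily $\mathcal F_1$ of at most $2r^2$ forms. For each, we compute a point in every component of the zero set of $Q+\sum_{f\in\mathcal F_1}f^2$ and test whether it lies in $S$. There are at most $(en/r)^{2r^2}$ subfamilies, and each takes $2^{\Oh(r^2)}L^{\Oh(1)}$ time by Proposition~\ref{prop:bpr}. Since $n/r\ge2$, the bound follows.
\end{proof}

\section{Conclusion}

Assuming ETH, we determined the complexity of \NR and \SF up to constant factors in the exponent. In particular, neither factor of the running time $2^{\Oh(r^3)}n^{\Oh(r^2)}$ can be substantially improved. All yes-instances that we construct have rational factorizations, so the lower bounds also hold when the factors must be rational.

We leave three questions open. First, our hard instances need not be slack matrices of polytopes. Is it equally hard to decide whether a given polytope has extension complexity at most $r$? Second, positive semidefinite rank at most $r$ can also be recognized in polynomial time for fixed $r$~\cite{ShitovPsd}. What is the optimal exponent for that problem? Third, our reductions only separate nonnegative rank $r$ from nonnegative rank at least $r+1$. Can $r$ be distinguished from $2r$ in $f(r)L^{o(r^2)}$ time?

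\begin{thebibliography}{99}

\bibitem{AGKM} S.~Arora, R.~Ge, R.~Kannan, and A.~Moitra. Computing a nonnegative matrix factorization---provably. \emph{SIAM J. Comput.} 45(4), 2016. Preliminary version in STOC 2012.

\bibitem{BPR} S.~Basu, R.~Pollack, and M.-F.~Roy. \emph{Algorithms in Real Algebraic Geometry}. Springer, 2nd edition, 2006.

\bibitem{BTN} A.~Ben-Tal and A.~Nemirovski. On polyhedral approximations of the second-order cone. \emph{Math. Oper. Res.} 26(2), 2001.

\bibitem{Bentert} M.~Bentert, F.~V.~Fomin, P.~A.~Golovach, S.~Saha, S.~Seetharaman, K.~Simonov, and A.~Upasana. Line cover and related problems. STACS 2026. arXiv:2512.17268.

\bibitem{Chistikov} D.~Chistikov, S.~Kiefer, I.~Maru\v{s}i\'c, M.~Shirmohammadi, and J.~Worrell. Nonnegative matrix factorization requires irrationality. \emph{SIAM J. Appl. Algebra Geom.} 1(1), 2017.

\bibitem{CohenRothblum} J.~E.~Cohen and U.~G.~Rothblum. Nonnegative ranks, decompositions, and factorizations of nonnegative matrices. \emph{Linear Algebra Appl.} 190, 1993.

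\bibitem{CLRS} T.~H.~Cormen, C.~E.~Leiserson, R.~L.~Rivest, and C.~Stein. \emph{Introduction to Algorithms}. MIT Press, 3rd edition, 2009.

\bibitem{Cygan} M.~Cygan, F.~V.~Fomin, \L.~Kowalik, D.~Lokshtanov, D.~Marx, M.~Pilipczuk, M.~Pilipczuk, and S.~Saurabh. \emph{Parameterized Algorithms}. Springer, 2015.

\bibitem{Fiorini} S.~Fiorini, S.~Massar, S.~Pokutta, H.~R.~Tiwary, and R.~de~Wolf. Exponential lower bounds for polytopes in combinatorial optimization. \emph{J. ACM} 62(2), 2015.

\bibitem{Gillis} N.~Gillis. \emph{Nonnegative Matrix Factorization}. SIAM, 2020.

\bibitem{IPZ} R.~Impagliazzo, R.~Paturi, and F.~Zane. Which problems have strongly exponential complexity? \emph{J. Comput. Syst. Sci.} 63(4), 2001.

\bibitem{LeeSeung} D.~D.~Lee and H.~S.~Seung. Learning the parts of objects by non-negative matrix factorization. \emph{Nature} 401, 1999.

\bibitem{Moitra} A.~Moitra. An almost optimal algorithm for computing nonnegative rank. \emph{SIAM J. Comput.} 45(1), 2016. Preliminary version in SODA 2013.

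\bibitem{PW} M.~P\u{a}tra\c{s}cu and R.~Williams. On the possibility of faster SAT algorithms. SODA 2010.

\bibitem{ShitovUniv} Y.~Shitov. A universality theorem for nonnegative matrix factorizations. arXiv:1606.09068, 2016.

\bibitem{ShitovReview} Y.~Shitov. The nonnegative rank of a matrix: hard problems, easy solutions. \emph{SIAM Review} 59(4), 2017.

\bibitem{ShitovPsd} Y.~Shitov. Matrices of bounded psd rank are easy to detect. \emph{SIAM J. Optim.} 28(3), 2018.

\bibitem{Vavasis} S.~A.~Vavasis. On the complexity of nonnegative matrix factorization. \emph{SIAM J. Optim.} 20(3), 2009.

\bibitem{Yannakakis} M.~Yannakakis. Expressing combinatorial optimization problems by linear programs. \emph{J. Comput. Syst. Sci.} 43(3), 1991.

\bibitem{Yarotsky} D.~Yarotsky. Error bounds for approximations with deep ReLU networks. \emph{Neural Networks} 94, 2017.

\end{thebibliography}
\end{document}
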